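\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\sE}{\mathsf E}
\newcommand{\sVar}{\operatorname{\mathsf{Var}}}
\newcommand{\sa}{\mathsf a}
\newcommand{\sj}{\mathsf j}
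\newcommand{\sk}{\mathsf k}
\newcommand{\sr}{\mathsf r}
\newcommand{\bb}{\bar\beta}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}

\title{The localisation length of the two-dimensional vertex-reinforced
jump process and the $\HH^{2|2}$ sigma model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the vertex-reinforced jump process (VRJP) on $\Z^2$ with
translation invariant finite-range initial rates $\beta J$. We prove that it is
exponentially localised for every $\beta>0$, and that its localisation length is
$e^{(2\pi\sigma+o(1))\beta}$ as $\beta\to\infty$. Here $\sigma=\sigma(J)$ is
explicit and equals $1$ for nearest-neighbour rates. This is the value predicted
by one-loop renormalisation of the $\HH^{2|2}$ sigma model. We also prove a
conjecture of Bauerschmidt, Helmuth and Swan on the two-point function of that
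model. The upper bound comes from a variational inequality for a random
star--mesh transformation, and the lower bound from a scale-by-scale
construction of flows.
\end{abstract}

\section{Introduction and results}

\subsection{Introduction}

The vertex-reinforced jump process (VRJP) is a continuous-time walk that prefers
vertices where it has already spent time. After a time change it is a Markov
process in a random environment, and this environment is the horospherical field
of the supersymmetric hyperbolic sigma model $\HH^{2|2}$ \cite{ST}. That model
was proposed as a simplified description of the Anderson transition
\cite{Zir,DSZ}. From both points of view dimension two is marginal: localisation
is expected at all parameters, but only beyond an exponentially large length.
This paper determines the exponent of that length.

Bauerschmidt, Helmuth and Swan \cite[Theorem~1.1]{BHS} proved that, for all
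translation invariant finite-range initial rates on $\Z^2$, the expected time
spent at the origin is infinite. Our main result strengthens this as follows.
Let $J\colon\Z^2\to[0,\infty)$ be even, with $J_0=0$ and with finite support
generating $\Z^2$, and set
\begin{equation}
 \Sigma=\frac12\sum_zJ_z\,zz^T,\qquad \sigma=\sqrt{\det\Sigma}.
\end{equation}
The localisation length $\xi(\beta)$ is the inverse of the exponential decay
rate of the environment; see \eqref{e:xi}.

\begin{theorem}\label{thm:main}
Consider the VRJP on $\Z^2$ with initial rates $\beta J_{j-i}$. For every
$\beta>0$ the length $\xi(\beta)$ is finite, and almost surely the process spends
a positive fraction of its time at the origin. Moreover,
\begin{equation}\label{e:main}
 \lim_{\beta\to\infty}\frac{\log\xi(\beta)}{\beta}=2\pi\sigma .
\end{equation}
In particular, $\xi(\beta)=e^{(2\pi+o(1))\beta}$ for nearest-neighbour rates.
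\end{theorem}

Exponential localisation was proved for small $\beta$ in \cite{DS,ST,ACK,CZ},
and for all $\beta$ in one dimension and on strips in \cite{DS,DMR14}. For all
$\beta$ on $\Z^2$, Sabot \cite{Sab} and Kozma and Peled \cite{KP} obtained
power-law decay of the environment and almost sure recurrence. Poudevigne-Auboiron
\cite{Pou} extended recurrence to all recurrent graphs. A recent paper of Wang
and Zeng \cite{WZ}, cited in \cite{BDKV}, announces in its title exponential
decay of fractional moments on $\Z^2$. We have not had access to its text, and we
claim no priority for exponential decay as such. Our main contribution is
\eqref{e:main}, with matching upper and lower bounds for every $J$. The proofs do
not use \cite{WZ}.

The constant in \eqref{e:main} is the one given by Polyakov's one-loop
calculation \cite{Pol}, adapted to the target $\HH^{2|2}$: the effective
stiffness at scale $\ell$ should be $\sigma\beta-\frac1{2\pi}\log\ell$, and
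localisation should set in when it reaches zero. For the compact $O(N)$ models,
$N\geq3$, exponential decay at all temperatures was proved recently
\cite{OAI1,DHY,Li}, and exact mass asymptotics for $N=4$ are given in
\cite{OAI2}. Like \cite{Li}, we follow the stiffness of a square from one scale
to the next, but our mechanism for its decrease is different.

Our starting point is that restricting the VRJP to a subset produces a VRJP with
random rates \cite{SZ,LW}; this was viewed as a renormalisation flow in
\cite{DMR24}. One step of the flow is a star--mesh transformation with
multiplicative noise. The noise lowers the stiffness, and Lemma~\ref{lem:two}
measures by how much, using a test function of two points. This lemma is in the
spirit of the resolvent method of \cite{LQSY}. The final passage to exponential
decay is a finite-volume fractional moment argument as in \cite{AM,ASFH,CZ}. For
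the lower bound we correct a family of flows one scale at a time. Incremental
correctors of this kind were used for a different model in \cite{CMOW}. The
planar Harnack inequality that we need is a discrete form of a known one; see
\cite{BS}.

\subsection{Model definitions}

\subsubsection{Vertex-reinforced jump process}

Let $W_{ij}=\beta J_{j-i}$, and call $\{i,j\}$ an edge if $W_{ij}>0$. The VRJP
$(X_t)$ starts at $0$ and jumps from $i$ to $j$ at rate $W_{ij}(1+L^j_t)$, where
$L^j_t$ is the time spent at $j$ before time $t$. By \cite[Theorem~1.2]{BHS} and
the proof of \cite[Theorem~1.1]{BHS}, the infinite-volume two-point function
$\ip{y_0^2}$ of the $\HH^{2|2}$ model with magnetic field $h>0$ is
\begin{equation}
 G_{\beta,h}(0)=\int_0^\infty \PP(X_t=0)\,e^{-ht}\,dt .
\end{equation}

\subsubsection{The random environment}

We use the random Schr\"odinger operator of Sabot, Tarr\`es and Zeng
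\cite{STZ,SZ}. For any connected, locally finite weights $W$ there is a positive
random field $V$ (denoted $2\beta$ in those papers) such that, for finitely
supported $\lambda\ge0$,
\[
 \E\, e^{-\frac12\sum_i\lambda_iV_i}
 =\exp\Big(-\sum_{\{i,j\}}W_{ij}\big(\sqrt{(1+\lambda_i)(1+\lambda_j)}-1\big)\Big)
 \prod_i(1+\lambda_i)^{-1/2}.
\]
Let $H=V-W$. For finite $\Lambda$ the restriction of $H$ to $\Lambda$ is positive
definite. We write $G^\Lambda$ for its inverse, extended by zero. It is the sum
over paths in $\Lambda$ of the weights $\prod W/\prod V$. Let $\psi^\Lambda>0$
solve $H\psi^\Lambda=0$ on $\Lambda$ and equal $1$ off $\Lambda$. Let
$\cF_\Lambda=\sigma(V_i:i\in\Lambda)$, and define
\begin{equation}
 W^\Lambda_{ij}=W_{ij}+(WG^\Lambda W)_{ij}\quad(i\ne j\text{ outside }\Lambda),
 \qquad
 U_x=\lim_{\Lambda\uparrow\Z^2}\frac{G^\Lambda(0,x)}{G^\Lambda(0,0)} .
\end{equation}
The limit is increasing, $U_0=1$, and $HU=0$ off the origin. In the language of
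the sigma model, $U_x=e^{t_x}$ is the horospherical field pinned at $0$. We use
the following facts from \cite[Proposition~1, Lemma~5 and Theorem~1]{SZ}; see
also \cite{LW}.
\begin{itemize}
\item[(P1)] The restrictions of $V$ to disjoint sets not joined by an edge are
independent.
\item[(P2)] Given $\cF_\Lambda$, the Schur complement of $H$ on $\Lambda^c$ has
the law of the operator $H$ built from the weights $W^\Lambda$.
\item[(P3)] $\psi^\Lambda$ converges almost surely along increasing boxes. If the
limit is zero, then the VRJP, run in the time scale
$s=\sum_i((1+L^i_t)^2-1)$, is a mixture of Markov processes with jump rates
$\frac12W_{ij}U_j/U_i$.
\end{itemize}
The localisation length is defined by
\begin{equation}\label{e:xi}
 \frac1{\xi(\beta)}=\liminf_{|x|\to\infty}\Big(-\frac1{|x|}\log\E\sqrt{U_x}\Big).
\end{equation}

\subsection{Results}

\subsubsection{Bounds on the localisation length}

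\begin{theorem}\label{thm:upper}
There are $C,\beta_0$ depending only on $J$ with the following property. Let
$\beta>0$, $\bb=\max(\beta,\beta_0)$ and
$\ell_*=\exp\big(2\pi\sigma\bb+C\sqrt{\bb}\log\bb\big)$. Then $\psi^\Lambda\to0$
and
\begin{equation}
 \E\sqrt{U_x}\le Ce^{-|x|/\ell_*}\qquad(x\in\Z^2).
\end{equation}
The same holds if the rates on the edges are independent positive random
variables, translation invariant in law, with $\E W_{ij}=\beta J_{j-i}$ and
$\E W_{ij}^2\le(\beta+1)^2J_{j-i}^2$.
\end{theorem}

\begin{theorem}\label{thm:lower}
For every $\epsilon>0$ and all sufficiently large $\beta$ there is $c>0$ such
that, for all sufficiently large $x$,
\begin{equation}
 \PP\Big(U_x\ge c\exp\big(-|x|\,e^{-(2\pi\sigma-\epsilon)\beta}\big)\Big)\ge\frac12 .
\end{equation}
\end{theorem}

\begin{remark}
Since $\E U_x\le1$, these bounds and H\"older's inequality show that
\eqref{e:main} is unchanged if $\E\sqrt{U_x}$ is replaced by any moment of order
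in $(0,1)$, or if $\liminf$ is replaced by $\limsup$.
\end{remark}

\subsubsection{Consequences for the walks and the sigma model}

It was conjectured in \cite[Remark~1.9]{BHS} that $G_{\beta,h}(0)$ is of order
$c_\beta/h$, with $c_\beta$ exponentially small in $\beta$. The next result
proves this.

\begin{corollary}\label{cor:G}
For every $\beta>0$, almost surely $L^x_t/t\to U_x/\sum_yU_y>0$ for all $x$, and
\begin{equation}
 \lim_{h\downarrow0}hG_{\beta,h}(0)=c_\beta:=\E\Big[\Big(\sum_yU_y\Big)^{-1}\Big]>0 .
\end{equation}
There is $c>0$ such that $e^{-(4\pi\sigma+o(1))\beta}\le c_\beta\le e^{-c\beta}$
as $\beta\to\infty$.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:upper}, $\sum_xe^{a|x|}U_x^2<\infty$ almost surely for some
$a>0$. The Markov process in (P3) is therefore positive recurrent, with invariant
measure $U^2$. Its local times are $l^x_s=(1+L^x_t)^2-1$. By the ergodic theorem
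$L^x_t/\sqrt s\to U_x/\|U\|_2$, and $s^{-1}\sum_xe^{a|x|}l^x_s$ stays bounded.
Since $L^x_t\le\sqrt{l^x_s}$, the Cauchy--Schwarz inequality lets us sum the
first limit over $x$. As $\sum_xL^x_t=t$, this gives the limit of $L^x_t/t$. The
second claim follows from $hG_{\beta,h}(0)=h^2\int_0^\infty\E L^0_t\,e^{-ht}dt$
and dominated convergence.

Let $r=C\ell_*\log\ell_*$ with $C$ large. Using $\E U_x\le1$ for $|x|\le r$ and
Theorem~\ref{thm:upper} for $|x|>r$, we get $\E(\sum_x U_x)^{1/2}=O(r)$. Jensen's
inequality gives the lower bound on $c_\beta$. For a finite set $B$, convexity
gives $c_\beta\le|B|^{-2}\sum_{x\in B}\E U_x^{-1}$. The upper bound thus follows
from Lemma~\ref{lem:neg}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Combine Theorems~\ref{thm:upper} and~\ref{thm:lower} with Corollary~\ref{cor:G}.
\end{proof}

\begin{corollary}
For every initial weight $a>0$, the linearly edge-reinforced random walk on
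$\Z^2$ is a mixture of positive recurrent Markov chains. Its conductances decay
exponentially, on a length at most $\exp(2\pi a+O(\sqrt a\log a))$ as
$a\to\infty$.
\end{corollary}

\begin{proof}
This walk is the jump chain of the VRJP with independent Gamma$(a,1)$ rates
\cite[Theorem~1]{ST}. By Theorem~\ref{thm:upper} and (P3), it is a mixture of
walks with summable conductances $W_{ij}U_iU_j$.
\end{proof}

\begin{remark}
We do not determine the prefactor of $\xi(\beta)$, nor the exact exponent of
$c_\beta$, which we expect to be $4\pi\sigma$.
\end{remark}

\section{Random star--mesh transformations}

\subsection{Eliminating a vertex}

Let $v\notin\Lambda$, and put $w=\sum_{j\ne v}W^\Lambda_{vj}$ and
$p_j=W^\Lambda_{vj}/w$. By (P2), given $\cF_\Lambda$ the variable
$A=\psi_v^{\Lambda\cup\{v\}}$ is inverse Gaussian with mean $1$ and shape $w$.
Thus, conditionally,
\begin{equation}\label{e:IG}
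 \E e^{tA}=e^{w-\sqrt{w^2-2tw}}\quad(t\le w/2),\qquad
 \E(A-1)^2=\frac1w,\qquad \E(A-1)^3=\frac3{w^2}.
\end{equation}
With $\pi=1_v+G^\Lambda W1_v\ge0$, adding $v$ to $\Lambda$ has the effect
\begin{equation}\label{e:step}
 W_{jk}\mapsto W_{jk}+Awp_jp_k,\qquad
 \psi\mapsto\psi+(A-1)\pi,\qquad G\mapsto G+\frac Aw\pi\pi^T .
\end{equation}
In particular $\psi^\Lambda$ is a martingale in $\Lambda$, with mean $1$. We
eliminate sets one vertex at a time, in a fixed order. We write $\sum_v$ for a
sum over the steps, and $\sE,\sVar$ for the mean and variance with respect to
independent $j,k$ with the law $p$ of the current step.

The equality case of the next lemma is known \cite{DMR17}.

\begin{lemma}\label{lem:exp}
Let $\Lambda\subset S$ be finite, let $\lambda$ be an $\cF_\Lambda$-measurable
vector, and put
\[
 X=\ip{\lambda,\psi^S-\psi^\Lambda},\qquad T=\ip{\lambda,(G^S-G^\Lambda)\lambda}.
\]
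Then $\E[e^{sX-s^2T/2}\mid\cF_\Lambda]\le1$ for $s\in\R$, with equality if
$s\lambda\le0$. If $T\le t\le1$ on an event $\cB$ and
$q=\PP(\cB^c\mid\cF_\Lambda)$, then conditionally on $\cF_\Lambda$,
\begin{equation}\label{e:mom}
\begin{gathered}
 \PP(|X|>a;\cB)\le2e^{-a^2/2t},\qquad |\E[X;\cB]|\le\sqrt{2qt},\\
 \E[X^2;\cB]\le(1+t)\big(\E[T;\cB]+2q\big).
\end{gathered}
\end{equation}
Finally, for deterministic $\lambda,\mu\ge0$ and an absolute constant $C$,
\begin{equation}\label{e:apriori}
 \E\ip{\lambda,G^S\mu}^{1/4}\le C\big(\|\lambda\|_1\|\mu\|_1\big)^{1/4}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{e:IG}, $\E\exp(s(A-1)-s^2A/2w)=e^{w-s-|w-s|}$. This is at most $1$, and
equals $1$ for $s\le0$. With \eqref{e:step} this proves the first claim. The
bounds \eqref{e:mom} follow from, respectively, Chernoff's bound, the inequality
$e^x\ge1+x$ with $s$ optimised, and
$e^{-T/2}\cosh X\ge(1-T/2)(1+X^2/2)$.

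For $\Lambda=\varnothing$ and $\lambda\ge0$ the equality case gives
$\E e^{-s^2T/2}\ge e^{-|s|\|\lambda\|_1}$. Hence
$\PP(T>t\|\lambda\|_1^2)\le Ct^{-1/2}$ and $\E T^{1/4}\le C\|\lambda\|_1^{1/2}$.
Two applications of the Cauchy--Schwarz inequality give \eqref{e:apriori}.
\end{proof}

\subsection{Energies}

The rule \eqref{e:step} for the weights makes sense on any finite network
containing $\Lambda$ and its neighbours. On such a network let
$\cE_W(\alpha)=\sum_{\{i,j\}}W_{ij}\alpha_{ij}^2$ for antisymmetric $\alpha$, and
write $\cE_W(g)=\cE_W(\nabla g)$, where $\nabla_{ij}g=g_j-g_i$. The monotonicity
in \eqref{e:E1} goes back to \cite{Pou}.

\begin{lemma}\label{lem:energy}
For every real function $g$,
\begin{align}
 \E\,\cE_{W^\Lambda}(g)+\E\sum_vw(\sE g_j-g_v)^2&=\cE_W(g),\label{e:E1}\\
 \E\sum_vw\big(\sE(g_j-g_v)^2\big)^2&\le16\|g\|_\infty^2\cE_W(g),\label{e:E2}\\
 \E\,\cE_{W^\Lambda}(g)^2&\le\cE_W(g)^2+16\|g\|_\infty^2\cE_W(g),\label{e:E3}\\
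 \E\exp\sum_{\{i,j\}}W^\Lambda_{ij}(1-\cos\nabla_{ij}g)&\le\exp\big(\tfrac12\cE_W(g)\big).\label{e:E4}
\end{align}
\end{lemma}

\begin{proof}
One step changes the energy by $-w(\sE g_j-g_v)^2+(A-1)w\sVar g$, which gives
\eqref{e:E1}. For \eqref{e:E2}, write
$\sE(g_j-g_v)^2=\sE(g_j^2-g_v^2)-2g_v\sE(g_j-g_v)$, apply \eqref{e:E1} to $g$ and
$g^2$, and use $\cE_W(g^2)\le4\|g\|_\infty^2\cE_W(g)$. The martingale part of the
energy has variance $\E\sum_vw(\sVar g)^2$, so \eqref{e:E3} follows from
\eqref{e:E2}.

For \eqref{e:E4}, let $m=|\sE e^{ig_j}|$. The new edges contribute
$Aw(1-m^2)/2$ to the exponent. By \eqref{e:IG} the mean of its exponential is
$e^{w(1-m)}$. The removed edges contributed $w\sE(1-\cos(g_j-g_v))\ge w(1-m)$.
\end{proof}

\subsection{Conductances}

For $F>0$ and $e=\{i,j\}$ write $F_e=F_iF_j$ and
$\cD_F(f)=\sum_eW_eF_e(\nabla_ef)^2$. If $HF=0$ on $S$ and $f$ vanishes off $S$,
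then $\ip{Ff,H(Ff)}=\cD_F(f)$. Moreover, $H(Ff)$ vanishes at a vertex of $S$
exactly when $f$ is harmonic there for the conductances $W_eF_e$. The kernel
$G^S-G^\Lambda$ is the reproducing kernel of the $H$-orthogonal complement of
$\R^\Lambda$ in $\R^S$. Hence, in Lemma~\ref{lem:exp},
\begin{equation}\label{e:var}
 T=\sup\big\{\ip{\lambda,Ff}^2:\ f=0\text{ off }S,\ f\text{ harmonic on }\Lambda,\ \cD_F(f)\le1\big\}.
\end{equation}

The following lemma is used only for the upper bound on $c_\beta$.

\begin{lemma}\label{lem:neg}
There is $c>0$ such that $\E U_x^{-2}\le2$ for $|x|\le e^{c\beta}$ and large $\beta$.
\end{lemma}

\begin{proof}
Let $S=\Lambda\setminus\{0\}$ for a large box $\Lambda$, and $\psi=\psi^S$.
Eliminate $x$ last. Then $\psi_x=A$, and $R_x:=G^S(x,x)/\psi_x^2$ equals
$1/(wA)$. Since $\E A^{-1}=1+1/w$ and $\E A^{-2}=1+3/w+3/w^2$, we have
$\E\psi_x^{-2}=1+3\E R_x$. By \eqref{e:var}, $R_x$ is the effective resistance
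from $x$ to $S^c$ for the conductances $W_e\psi_e$.

Choose a finite set $B\supset[-r,r]^2\cap\Z^2$ each of whose vertices is joined
to $0$ by a unit flow $\theta$ in $B$ with $\sum_e\theta_e^2/J_e\le C\log r$. The
number $M=\max_{x\in B}\E\psi_x^{-2}$ is finite, because $\psi_x$ is at least the
weight of one path to $0$. Thomson's principle gives
$M\le1+C\beta^{-1}M\log r$, so $M\le2$ if $\log r\le c\beta$. Finally
$0\le\psi_x-G^\Lambda(0,x)/G^\Lambda(0,0)\le\psi^\Lambda_x\to0$ by
Theorem~\ref{thm:upper}, and Fatou's lemma applies.
\end{proof}

In the rest of the paper $R$ is the range of $J$. A \emph{cell} of side
$\ell\in\mathbb N$ is a square $\ell(z+[0,1)^2)$, $z\in\Z^2$, or the set of
vertices in it. The distance between cells is the sup-distance between their
indices $z$, and $Q^{(m)}$ is the union of the cells within distance $m$ of $Q$.

\section{Proof of Theorem~\ref{thm:upper}}

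Constants in this section depend only on $J$. If the rates are random, all lemmas
are applied conditionally on them.

\subsection{A variational inequality}

Consider a finite network with Laplacian $\cL_W$. For an antisymmetric function
$\varphi$ of two vertices, define
\[
 Z_W(\varphi)=\tr(\cL_W\varphi\cL_W\varphi^T)=\sum_{e,e'}W_eW_{e'}(\nabla_e\nabla_{e'}\varphi)^2,
 \qquad
 \cN(\varphi)^2=\E\sum_vw\,\sE(\varphi_{vj}+\varphi_{jk}+\varphi_{kv})^2 ,
\]
where $\nabla_e$ and $\nabla_{e'}$ act on the first and second variables.

\begin{lemma}\label{lem:two}
If $\varphi$ is supported in $\Lambda\times\Lambda$, then for every function $u$,
\begin{equation}\label{e:two}
 \E\,\cE_{W^\Lambda}(u)\le\cE_W(\nabla u+\varphi)+\tfrac12Z_W(\varphi)+\cN(\varphi)^2 .
\end{equation}
If $\varphi_{ij}=g_ih_j-h_ig_j$ with $|g|,|h|\le1$, then
$\cN(\varphi)^2\le16(\cE_W(g)+\cE_W(h))$.
\end{lemma}

\begin{proof}
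Consider the elimination of one vertex $v$. The new weights are
$\bar W+(A-1)K$, where $K_{jk}=wp_jp_k$ and $\bar W$ corresponds to $A=1$. Put
\[
 f(x)=\sE\varphi_{jx}-\varphi_{vx},\qquad \omega_{jk}=\varphi_{vj}+\varphi_{jk}+\varphi_{kv}.
\]
We replace $u$ by $u-w(A-1)f$, which does not change $u$ off $\Lambda$. We claim
that the mean of $\cE(\nabla u+\varphi)+\frac12Z(\varphi)$ then increases by at
most $w\sE\omega_{jk}^2$. This proves \eqref{e:two}, because $\varphi$ vanishes
on the vertices that remain at the end.

Let $\alpha=\nabla u+\varphi$ and $a_j=\alpha_{vj}$. Write
$\omega_{jk}=b_k-b_j+\omega^0_{jk}$, where $b$ has mean zero under $p$ and
$\omega^0$ has mean zero in each variable. Then $b-f$ is constant, $\omega^0$ is
the doubly centred part of $\varphi$, and
$\alpha_{jk}=(a+b)_k-(a+b)_j+\omega^0_{jk}$. By \eqref{e:IG}, the mean of the new
energy is
\[
 \cE_{\bar W}(\alpha)+w\cE_{\bar W}(f)-2\cE_K(\alpha,\nabla f)+3\cE_K(f).
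\]
Here $\cE_K(\alpha,\nabla f)=w\sE[(a+b)b]$, $\cE_K(f)=w\sE b^2$, and
\[
 \cE_{\bar W}(\alpha)-\cE_W(\alpha)=w\big(\sVar(a+b)+\tfrac12\sE(\omega^0)^2-\sE a^2\big).
\]
Hence the mean change of the energy is
\begin{equation}\label{e:dE}
 w\big(-(\sE a)^2+2\sE b^2+\tfrac12\sE(\omega^0)^2\big)+w\cE_{\bar W}(f).
\end{equation}
Next, $\cL_W=\cL_{\bar W}+w\,dd^T$ with $d=p-1_v$. We have $\varphi^Td=f$, and
$d^T\varphi d=0$ by antisymmetry. So $Z_W=Z_{\bar W}+2w\cE_{\bar W}(f)$. The mean
of the new value of $Z$ is $Z_{\bar W}+Z_K/w$, and $Z_K=w^2\sE(\omega^0)^2$. Thus
the mean change of $\frac12Z$ is $-w\cE_{\bar W}(f)+\frac12w\sE(\omega^0)^2$.
Adding \eqref{e:dE} gives $-w(\sE a)^2+w\sE\omega^2$, as claimed.

For the last statement, $\omega_{jk}=(g_j-g_v)(h_k-h_v)-(h_j-h_v)(g_k-g_v)$. So
$\sE\omega^2\le(\sE(g_j-g_v)^2)^2+(\sE(h_j-h_v)^2)^2$, and \eqref{e:E2} applies.
\end{proof}

\subsection{Decrease of the stiffness}

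In this section we apply to $\R^2$ an area-preserving linear map that makes
$\Sigma=\sigma I$. Cells become parallelograms of area $\ell^2$ and diameter
$O(\ell)$. Let $Q^\circ$ be the set of vertices of a cell $Q$ whose neighbours
all lie in $Q$, and define
\begin{equation}
 \sa(Q)=\frac1{2\ell^2}\sum_{i\in Q\setminus Q^\circ}\sum_{j\notin Q^\circ}W^{Q^\circ}_{ij}(j-i)(j-i)^T,
 \qquad \kappa(\ell)=\|\E\,\sa(Q)\|.
\end{equation}
Then $\kappa(1)=\sigma\beta$, and $\E(\tr\sa(Q))^2\le C\bb^2$ by \eqref{e:E3}.
Different sets $Q^\circ$ are not joined by edges, so their eliminations do not
interact. The matrices $\sa(Q)$ of two cells at distance at least $C$ are
independent.

\begin{proposition}\label{prop:step}
Let $\beta_0$ be large, $1/\bb\le\gamma\le1/2$, and
$\kappa\ge\max(\kappa(\ell),1/\bb)$. Then there is a multiple $L\geq\bb\ell$ of
$\ell$ with
\[
 \kappa(L)\le(1-\gamma+C\gamma^2)\kappa,\qquad \log(L/\ell)\le2\pi\gamma\kappa+C\log\bb .
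\]
\end{proposition}

\begin{proof}
Put $\delta=1/\bb$, $r=\ell/\delta$, $n=2\pi\gamma\kappa+n_0$ and $r'=re^{n+1}$,
where $n_0$ is a large constant. Let $L$ be the least multiple of $\ell$ with
$\delta^2L\ge r'$, and let $P$ be a cell of side $L$. We bound $\E\sa_{11}(P)$;
the argument is the same for every unit direction.

\emph{The test function.} Fix a smooth decreasing $\chi_0$ equal to $1$ on
$(-\infty,0]$ and to $0$ on $[1,\infty)$, and let
\[
 \chi(t)=\frac\gamma n\int_0^n\chi_0(t-s)\,ds,\qquad \phi(z)=-z_1\chi\big(\log(|z|/r)\big).
\]
Then $\phi(z)=-\gamma z_1$ for $|z|\le r$, and $\phi(z)=0$ for $|z|\ge r'$. Since
$|\chi'|\le\gamma/n$, $\int|\chi'|=\gamma$ and $\int\chi''^2\le C\gamma^2/n^2$,
\begin{equation}\label{e:hess}
 \int|\nabla^2\phi|^2=\int(\Delta\phi)^2=\pi\int(4\chi'^2+\chi''^2)\le\frac{4\pi\gamma^2}n\Big(1+\frac Cn\Big).
\end{equation}
Direct differentiation also gives
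\begin{equation}\label{e:der}
 \frac{|\phi|}{r'^2}+\frac{|\nabla\phi|}{r'}+|\nabla^2\phi|+r|\nabla^3\phi|\le\frac{C\gamma}{n(r+|z|)} .
\end{equation}
The function $\phi/\gamma$ is an average of dilates $s\phi_1(z/s)$, $s\le r'$, of
one smooth, odd, compactly supported function. Hence
\begin{equation}\label{e:fourier}
 \phi(z)=\int\hat\phi(p)\sin(p\cdot z)\,dp,\qquad \int(|p|+1/r')|\hat\phi(p)|\,dp\le C\gamma .
\end{equation}
Let $0\le\zeta\le1$ vanish within distance $\delta L$ of $P^c$, equal $1$ beyond
distance $2\delta L$, and satisfy $|\nabla^m\zeta|\le C(\delta L)^{-m}$ for
$m=1,2$. Set $\varphi(x,y)=\zeta(x)\zeta(y)\phi(y-x)$ and $u(x)=x_1$.

First eliminate $Q^\circ$ for every cell $Q\subset P$ of side $\ell$. Keep the
resulting edges inside $P$, and give the edges leaving $P$ half their weight. All
these edges have length $O(\ell)$. Apply Lemma~\ref{lem:two} to this network,
with $\Lambda$ the remaining part of $P^\circ$, and take expectations. The
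left-hand side of \eqref{e:two} becomes $L^2\E\sa_{11}(P)$. We bound the three
terms on the right.

\emph{First term.} On each edge,
$(\nabla u+\varphi)_{ij}=(j_1-i_1)(1-\gamma\zeta(i)\zeta(j))$. The mean energy is
therefore at most $L^2\kappa((1-\gamma)^2+C\delta\gamma)$.

\emph{Third term.} We have $\zeta(x)\zeta(y)\sin(p\cdot(y-x))=g_xh_y-h_xg_y$,
where $g=\zeta\cos(p\cdot x)$ and $h=\zeta\sin(p\cdot x)$. These functions have
mean energy at most $CL^2\kappa(|p|+1/r')^2$. By Lemma~\ref{lem:two},
\eqref{e:fourier} and Minkowski's inequality,
$\E\cN(\varphi)^2\le CL^2\kappa\gamma^2$.

\emph{Second term.} Let $e,e'$ be edges starting in cells $Q,Q'$, viewed as
vectors, and let $x\in Q$, $y\in Q'$ be any points of the plane in these cells.
By \eqref{e:der},
\[
 (\nabla_e\nabla_{e'}\varphi)^2\le\ip{e,\nabla^2\phi(y-x)e'}^2
 +\frac{C\delta\gamma^2}{n^2}\,\frac{|e|^2|e'|^2}{(r+|x-y|)^2}\,1_{|x-y|\le2r'} .
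\]
Sum over the edges and average over $x$ and $y$. For independent cells we use
$\E\tr(\sa(Q)B\sa(Q')B)\le\kappa^2\tr B^2$ for symmetric $B$. These pairs
contribute at most $L^2\kappa^2(\int|\nabla^2\phi|^2+C\delta\gamma^2/n)$. For the
$O(L^2/\ell^2)$ other pairs, $\nabla^2\phi(y-x)=0$. They contribute at most
$CL^2\bb^2\delta^3\gamma^2\le CL^2\kappa\gamma^2$. By \eqref{e:hess}, the choice
of $n$ and $\delta\le\gamma$, we obtain
$\frac12\E Z(\varphi)\le L^2\kappa(\gamma+C\gamma^2)$.

The three bounds add up to $L^2\kappa(1-\gamma+C\gamma^2)$.
\end{proof}

\subsection{Exponential decay}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Iterate Proposition~\ref{prop:step} with $\gamma=\bb^{-1/2}\log\bb$, starting from
$\ell=1$ and $\kappa=\sigma\bb$. After $O(\gamma^{-1}\log\bb)$ steps we reach a
scale $\ell>R$ with $\kappa(\ell)\le1/\bb$ and
\[
 \log\ell\le\frac{2\pi\sigma\bb}{1-C\gamma}+\frac{C\log^2\bb}{\gamma}
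 \le2\pi\sigma\bb+C'\sqrt{\bb}\log\bb .
\]
From now on cells have side $\ell$. Fix a vertex $y$. For a finite set
$I\not\ni y$ let $\pi_I=(G^{\Lambda\setminus I}W1_I)(y)$, the weight of the paths
from $y$ stopped on hitting $I$. We let $\Lambda\uparrow\Z^2$ by monotone
convergence at the end. Since $\pi_I\le\psi_y^{\Lambda\setminus I}$, we have
$\E\pi_I\le1$.

Let $I\subset Q$ and $y\notin Q^{(5)}$, and put $B=Q^{(4)}$ and
$Y=Q^{(5)}\setminus B$. Splitting paths at their first and last visits to $Y$
gives $\pi_I=\ip{\mu,G^{\Lambda\setminus I}\eta}$, where for $j\in Y$
\[
 \mu_j=(WG^{\Lambda\setminus Q^{(5)}})(j,y),\qquad \eta_j=\sum_{i\in I}W^{B\setminus I}_{ji}.
\]
The vectors $\mu$ and $\eta$ are independent by (P1), and are measurable with
respect to $\cF_{\Lambda\setminus(I\cup Y)}$. Moreover
$\|\mu\|_1=\pi_{Q^{(5)}}\le\sum_{Q'\subset Q^{(5)}}\pi_{Q'}$.

Let $g$ equal $1$ on $Q^{(1)}$, vanish off $Q^{(3)}$, and be
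$C/\ell$-Lipschitz. Once the interiors of the cells in $B\setminus Q$ are
eliminated, its mean energy is at most $C\kappa(\ell)$. Hence
$\E\|\eta\|_1\le\E\cE_{W^{B\setminus I}}(g)\le C/\bb$ by \eqref{e:E1}. By (P2) we
may apply \eqref{e:apriori} conditionally on $\cF_{\Lambda\setminus(I\cup Y)}$.
This gives
\[
 \E\pi_I^{1/4}\le C\bb^{-1/4}\max_{Q'\subset Q^{(5)}}\E\pi_{Q'}^{1/4}.
\]
For large $\beta_0$ the prefactor is at most $1/2$. Iterating,
$\E\pi_I^{1/4}\le Ce^{-\operatorname{dist}(y,Q)/C\ell}$. Now
$U_y=\pi_{\{0\}}$, and $\E U_y^{1/2}\le(\E U_y^{1/4})^{2/3}$ by H\"older's
inequality and $\E U_y\le1$. Finally, if $\Lambda$ is a box made of cells, then
$\psi^\Lambda_y$ is at most the sum of $\pi_Q$ over the cells bordering
$\Lambda$. So $\psi^\Lambda_y\to0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:lower}}

We return to the standard coordinates and fix $\epsilon\in(0,1/10)$. Constants
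may now depend on $J$ and $\epsilon$. The notation $o(1)$ refers to
$\beta\to\infty$, uniformly in the scale. We write $e\in Q$ if the midpoint of
the edge $e$ lies in $Q$, and $x_Q$ for the lower left corner of a cell $Q$.

\subsection{Flows and circuits}

To a function $\varphi$ on $\R^2$ we associate the flow
\begin{equation}\label{e:flow}
 \sj_{(x,x+z)}(\varphi)=\frac{J_z}{\det\Sigma}\sum_{z'}J_{z'}\det(z,z')\,\varphi\Big(x+\frac{z+z'}2\Big).
\end{equation}
It changes sign when the edge is reversed and vanishes for constant $\varphi$. It
is divergence free, by antisymmetry in $z,z'$. For $\varphi=\ip{a,\cdot}$ it
equals $J_z\det(z,\Sigma a)/\det\Sigma$. In that case the mean current
$\frac12\sum_zz\,\sj_{(0,z)}$ is $a$ rotated by a right angle, and
$\frac12\sum_z\sj_{(0,z)}^2/J_z=\ip{a,\Sigma a}/\det\Sigma$.

Let $R_1$ be a large constant, and let $Y_e$ be the set of points of
$\frac12\Z^2$ within distance $R_1$ of the midpoint of $e$. For scalar or
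vector-valued $\varphi$ define
\[
 M_e(\varphi)=\frac{\sj_e(\varphi)\sj_e(\varphi)^T}{J_e}
 +\epsilon'\sum_{y,y'\in Y_e}(\varphi(y)-\varphi(y'))(\varphi(y)-\varphi(y'))^T,
 \qquad |\varphi|_e^2=\tr M_e(\varphi).
\]
Here $\epsilon'>0$ is so small that $\bar\rho$, the sum of $M_e(\id)$ per vertex,
satisfies $(\det\bar\rho)^{-1/2}>(1-\epsilon)\sigma$. This is possible because
$\bar\rho=\Sigma/\det\Sigma+O(\epsilon')$. The seminorm $|\varphi|_e$ is
comparable to the oscillation of $\varphi$ on $Y_e$. Consequently, if
$|\nabla g-B|\le t$ on the convex hull of $\varphi(Y_e)$, then
\begin{equation}\label{e:chain}
 |g\circ\varphi-B\varphi|_e\le Ct|\varphi|_e,\qquad\text{while}\qquad M_e(B\varphi)=BM_e(\varphi)B^T .
\end{equation}

\begin{lemma}\label{lem:circuit}
Let $Q$ be a cell of side $\ell\ge\ell_0$, where $\ell_0$ is a large constant.
Let $\Phi\colon\R^2\to\R^2$ move points by at most $\ell/10$, and let
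$m\in\{2,6\}$. For every function $f$ there is a nearest-neighbour circuit around
$Q^{(m)}$, at sup-distance between $(m+1.8)\ell$ and $(m+2.3)\ell$ from the
centre of $Q$, such that the oscillation of $f$ on its $R$-neighbourhood is at
most
\[
 \frac C\ell\sum_{e\in Q^{(m+2)}}|\nabla_ef|\,|\Phi|_e .
\]
\end{lemma}

\begin{proof}
Label each face of $\Z^2$ by the sup-distance from the image of its centre under
$\Phi$ to the centre of $Q$. For $s\in[(m+2)\ell,(m+2.1)\ell]$, let $\Gamma_s$ be
the outer boundary of the component of faces with label less than $s$ that
contains $Q$. It lies in the stated annulus, and each of its bonds separates a
label less than $s$ from a label at least $s$.

Nearest neighbours of $\Z^2$ are joined by paths of edges of bounded length. So,
for large $R_1$, the oscillation is at most the sum of $|\nabla_ef|$ over the
edges within distance $R_1-2$ of $\Gamma_s$. A given edge occurs in this sum for
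a set of $s$ of measure at most $C|\Phi|_e$. Now average over $s$.
\end{proof}

\subsection{Good cells}

Let $K=\lceil(\log\beta)^{2/3}\rceil$ and $\ell_n=\ell_0K^n$. An \emph{$n$-cell}
is a cell $Q$ of side $\ell_n$. We write $Q^+=Q^{(10)}$ and $\psi^Q=\psi^{Q^+}$.
Starting from $\Phi_0=\id$, we will construct random maps
$\Phi_n\colon\R^2\to\R^2$ with three properties. They move points by at most
$\ell_n/10$. They are covariant under translations in $\ell_n\Z^2$. Their
restriction to the $R_1$-neighbourhood of an $n$-cell $Q$ is
$\cF_{Q^+}$-measurable. For a constant $C_1$, define
\begin{equation}
 \sr(Q)=\frac1{\ell_n^2}\sum_{e\in Q}\frac{M_e(\Phi_n)}{\psi^Q_e},\qquad
 \rho_n=\E[\sr(Q);\tr\sr(Q)\le C_1].
\end{equation}
The stiffness at scale $\ell_n$ will be measured by $\beta/\sqrt{\det\rho_n}$.

\begin{definition}
An $n$-cell $Q$ is \emph{good} if the following hold, and \emph{bad} otherwise.
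\begin{itemize}
\item[(a)] $\sum_{e\in Q^{(8)}}|\Phi_n|_e^2/\psi^Q_e\le C_1\ell_n^2$.
\item[(b)] Some $\zeta$ equal to $1$ on $Q^{(9)}$ and to $0$ off $Q^+$ has
$\cD_{\psi^Q}(\zeta)\le C_1\beta$.
\item[(c)] For each of the four adjacent cells $Q'$ there is $y\in Q$ with
$\psi^Q_y/\psi^{Q'}_y\in[\frac12,2]$.
\end{itemize}
\end{definition}

Goodness is $\cF_{Q^{(18)}}$-measurable, so it is independent for cells at
distance greater than $50$.

\begin{lemma}\label{lem:b}
If $C_1$ is large, then at every scale (b) fails with probability at most
$e^{-\beta}$.
\end{lemma}

\begin{proof}
Let $I=Q^{(9)}$, $\Lambda=Q^+\setminus I$, and
$\eta_i=\sum_{j\notin Q^+}W^\Lambda_{ij}$ for $i\in I$. Choose $\zeta$ harmonic on
$\Lambda$. The Schur complement formula gives
$\cD_{\psi^Q}(\zeta)=\ip{\eta,\psi^Q}=\ip{\eta,G^{Q^+}\eta}=:Y$.
Lemma~\ref{lem:exp} with $\lambda=\eta$ and $s=1$ gives
$\E e^{Y/2}\le\E e^{\|\eta\|_1}$. The latter is at most $e^{C\beta}$ by
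\eqref{e:E4}, applied to a $C/\ell_n$-Lipschitz function equal to $\pi/2$ on $I$
and to $0$ off $Q^+$.
\end{proof}

\begin{lemma}\label{lem:harnack}
Let $Q$ be good, and let $F>0$ satisfy $HF=0$ on $Q^+$. Put
$\chi_Q=(F/\psi^Q)(x_Q)$.
\begin{itemize}
\item[(i)] $F/\psi^Q\asymp\chi_Q$ on $Q^{(6)}$. If an adjacent cell $Q'$
satisfies the same hypotheses, then $\chi_{Q'}\asymp\chi_Q$.
\item[(ii)] To every function $f$ one can associate numbers $f_Q$ and
$\varepsilon_Q\geq0$ with
\[
 \varepsilon_Q^2\le\frac C{\beta\chi_Q^2}\sum_{e\in Q^{(4)}}W_eF_e(\nabla_ef)^2
\]
and the following properties. For adjacent cells,
$|f_Q-f_{Q'}|\le\varepsilon_Q+\varepsilon_{Q'}$. If $f=0$ on $Q^{(5)}$ then
$f_Q=0$. If $f$ is harmonic on $Q^+$ then $|f-f_Q|\le\varepsilon_Q$ on $Q^{(2)}$.
\end{itemize}
\end{lemma}

\begin{proof}
The function $\chi=F/\psi^Q$ is harmonic on $Q^+$ for the conductances
$W_e\psi^Q_e$. Test this against $\zeta^2/\chi$, and use
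\[
 (\chi_i-\chi_j)\Big(\frac{\zeta_i^2}{\chi_i}-\frac{\zeta_j^2}{\chi_j}\Big)
 =(\zeta_i-\zeta_j)^2-\chi_i\chi_j\Big(\frac{\zeta_i}{\chi_i}-\frac{\zeta_j}{\chi_j}\Big)^2 .
\]
Since $\log^2t\le(t-1)^2/t$, property (b) gives
$\sum_{e\in Q^{(8)}}W_e\psi^Q_e(\nabla_e\log\chi)^2\le C_1\beta$. By
Lemma~\ref{lem:circuit} with $m=6$, property (a) and the Cauchy--Schwarz
inequality, $\log\chi$ has bounded oscillation near a circuit around $Q^{(6)}$.
The maximum principle and (c) give (i).

For (ii), take the circuit for $f$ with $m=2$. Let $f_Q$ be a value of $f$ on it,
and let $\varepsilon_Q$ be the oscillation on its $R$-neighbourhood. The bound on
$\varepsilon_Q$ follows from (a) and (i). Circuits of adjacent cells intersect,
since each has points inside and outside the other. The last property is the
maximum principle.
\end{proof}

\subsection{The inductive step}

\begin{proposition}\label{prop:ind}
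Fix $C_0\ge1$, and let $C_1\ge2000C_0$ be as in Lemma~\ref{lem:b}. Suppose that
$\beta$ is large, that $n$-cells are bad with probability at most $\beta^{-10}$,
and that $C_0^{-1}I\le\rho_n\le C_0I$. Then $\Phi_{n+1}$ can be chosen so that
$(n+1)$-cells are bad with probability at most $\beta^{-10}$ and
\begin{equation}\label{e:rec}
 \rho_n^{-1/2}\rho_{n+1}\rho_n^{-1/2}=I+\nu_nB,\qquad
 \nu_n=\frac{\sqrt{\det\rho_n}\,\log K}{2\pi\beta},
\end{equation}
where $\|B\|\le16$ and $\tr B\le2+o(1)$.
\end{proposition}

\begin{proof}
We drop the index $n$ from $\ell,\Phi,\rho,\nu$. The letter $Q$ denotes $n$-cells
and $P$ denotes $(n+1)$-cells. Put $\tau=\beta^{-0.4}$ and
$\omega=(\log K)^{20}$. Note that $C^K=\beta^{o(1)}$ and
$\log\omega/\beta=o(\nu)$.

\medskip\noindent\emph{Step 1: construction of $\Phi_{n+1}$.}
Call a bad cell $Q$ a \emph{seed} if all bad cells in $Q^{(1000)}$ lie in
$Q^{(50)}$ and $Q$ is lexicographically first among them. Seeds are at distance
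more than $1000$ from each other. For each seed $Q$, let $\Theta$ act on
$Q^{(100)}$ as a rescaled copy of a fixed Lipschitz self-map that fixes the
boundary and collapses $Q^{(60)}$ to a point. Elsewhere let $\Theta$ be the
identity.

Let $|y|_\rho=\ip{y,\rho^{-1}y}^{1/2}$ and
$\Delta_\rho=\operatorname{div}\rho\nabla$. Let $g_r$ be the dilates of a smooth
probability density that is a fixed function of $|y|_\rho$ up to normalisation,
with $g_r$ supported in $r\le|y|_\rho\le2r$. By Newton's theorem there is a
compactly supported $\sk$ with
\[
 \Delta_\rho\sk=g_{\omega\ell}-g_{K\ell/\omega}.
\]
It is constant on $\{|y|_\rho\le\omega\ell\}$, and
$|\nabla^m\sk|\le C(\omega\ell+|y|)^{-m}$ for $m=1,2,3$.

For $Q\subset P$ put $\delta^Q_x=\psi^P_x/\psi^Q_x-1$ and
$\delta_Q=\delta^Q_{x_Q}$. Let $\cS$ consist of the cells $Q\subset P$ with
$x_Q-x_P\in30\ell\Z^2$ for which the support of $\sk(\cdot-x_Q)$ is at distance at
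least $K\ell/\omega$ from $P^c$. On each $P$ define
\begin{equation}
 h=2(30\ell)^2\sum_{Q\in\cS}\delta_Q1_{|\delta_Q|\le\tau}\,\sk(\cdot-x_Q),\qquad \Xi=\rho\nabla h,
\end{equation}
and set $\Phi_{n+1}=(\id+\Xi)\circ\Theta\circ\Phi$. We have
$|\nabla\Xi|\le C\tau\log K$ and $|\Xi|\le CK\tau\ell$, and $\Xi$ vanishes near
the boundaries of the $(n+1)$-cells. Hence $\Phi_{n+1}$ has the three required
properties.

\medskip\noindent\emph{Step 2: a rough comparison of scales.}
Fix $P$. Let $\cA_1$ be the event that the bad cells in $P^{(30)}$ are within
distance $50$ of each other. Then $\PP(\cA_1^c)\le CK^4\beta^{-20}$. On $\cA_1$,
call a cell in $P^{(30)}$ \emph{clear} unless it is within distance $50$ of the
first bad cell there. Clear cells are good.

Let $S$ be one of the six sets $P^{(20)}$, $P^+$, and $P'^+$ with $P'$ adjacent
to $P$. Let $Q\subset P^{(15)}$ satisfy $Q^+\subset S$, and let $x\in Q^{(1)}$.
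Apply Lemma~\ref{lem:exp} with $\Lambda=Q^+$ and $\lambda=1_x/\psi^Q_x$, so that
$X=\psi^S_x/\psi^Q_x-1$. If $\cA_1$ occurs and $Q$ is clear, a straight line of
$O(K)$ clear cells leads from $Q$ to a cell $Q'$ with
$Q'^{(5)}\cap S=\varnothing$. Use \eqref{e:var} with $F=\psi^{P^{(30)}}$, and
Lemma~\ref{lem:harnack} along this line. We obtain
\begin{equation}\label{e:rough}
 T\le C^K/\beta\le\beta^{-0.9}.
\end{equation}
By \eqref{e:mom}, the conditional probability given $\cF_{Q^+}$ that
\eqref{e:rough} holds and $|X|>\tau$ is at most $2e^{-\beta^{0.1}/2}$.

Give the edges $e\in Q$ the $\cF_{Q^+}$-measurable weights
\[
 \mu_e=\frac{|\Phi|_e^2}{\ell^2\psi^Q_e}\,1_{\tr\sr(Q)\le C_1},
\]
whose sum is at most $C_1$. Call $e\in Q$ \emph{exceptional} if
$|\psi^S/\psi^Q-1|>\tau$ at one of its endpoints, for one of the above sets
$S\supset Q^+$. Let $\cA_2\subset\cA_1$ be the event that, for every clear
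$Q\subset P^{(15)}$, the exceptional edges of $Q$ have total weight at most
$\beta^{-3}$, and $|\psi^S/\psi^Q-1|\le\tau$ at $x_Q$ for all these $S$. By
Markov's inequality $\PP(\cA_2^c)\le\beta^{-19}$. On $\cA_2$,
Lemma~\ref{lem:harnack} gives $\psi^S\asymp\psi^Q$ on $Q^{(6)}$ for these $Q$ and
$S$.

\medskip\noindent\emph{Step 3: the cell $P$ is good.}
On $\cA_2$, property (c) holds with $y=x_Q$ for any clear $Q\subset P$. For (a),
consider the cells $Q\subset P^{(8)}$. If $Q$ is not clear, then the first bad
cell is a seed, so $|\Phi_{n+1}|_e=0$ for $e\in Q$. On a bounded number of clear
cells, $|\Phi_{n+1}|_e\le C|\Phi|_e$. On all the others,
$|\Phi_{n+1}|_e\le(1+o(1))|\Phi|_e$. Hence the sum in (a) is at most
\[
 C\ell^2+2\ell^2\sum_{Q\subset P^{(8)}}\sum_{e\in Q}\mu_e .
\]
The $289K^2$ inner sums are bounded, have finite range of dependence, and have
mean $\tr\rho\le2C_0$. By Hoeffding's inequality, (a) holds on $\cA_2$ outside an
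event of probability $Ce^{-cK^2}\le\beta^{-19}$. With Lemma~\ref{lem:b}, $P$ is
bad with probability at most $\beta^{-10}$.

\medskip\noindent\emph{Step 4: variances.}
Let $\cA\subset\cA_2$ be the event that, in addition, $P^{(30)}$ contains no bad
$n$-cell. Let $\cA_e\subset\cA$ be the event that, in addition, $e$ is not
exceptional. Then
\begin{equation}\label{e:q}
 \PP(\cA^c)\le\beta^{-9},\qquad \sum_{e\in Q}\E[\mu_e;\cA_e^c]\le2\beta^{-3}.
\end{equation}
We claim that for $Q,Q'\subset P$,
\begin{align}
 \E[\delta_Q^4;\cA]\le C\nu^2,\qquad \E[\delta_Q^2;\cA]&\le(1+o(1))\nu,\label{e:V1}\\
 \textstyle\sum_{e\in Q}\sum_{x\in e}\E[\mu_e(\delta^Q_x-\delta_Q)^2;\cA_e]&=o(\nu),\label{e:V2}\\
 \E[(\delta_Q-\delta_{Q'})^2;\cA]&=o(\nu)\quad\text{if }30\le\operatorname{dist}(Q,Q')\le C\omega,\label{e:V3}\\
 \textstyle\E[(\sum_{Q\in\cS}a_Q\delta_Q)^2;\cA]&=o(\nu)\quad\text{if }\textstyle\sum|a_Q|\le C,\ |a_Q|\le C\omega^2/K^2 .\label{e:V4}
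\end{align}
In each case we use Lemma~\ref{lem:exp} with $S=P^+$ and with $\Lambda$ the union
of the sets $Q^+$ involved. These sets are not joined by edges, so
$\psi^\Lambda=\psi^Q$ on each of them. By \eqref{e:mom} and \eqref{e:q} it
suffices to bound $T$, which we do using \eqref{e:var} with $F=\psi^{P^{(20)}}$.

On $\cA$ we have $\chi_Q=1+O(\tau)$ for all $Q\subset P^{(15)}$. So for every $f$
in \eqref{e:var}, $\sum_Q\varepsilon_Q^2\le C/\beta$. Thus $(f_Q)$ is a function
on the lattice of cells, supported in a box of side $O(K)$, with Dirichlet energy
$O(1/\beta)$. The logarithmic bounds on the Green function of $\Z^2$ give
\[
 f_Q^2\le\frac{C\log K}\beta,\qquad
 (f_Q-f_{Q'})^2+\Big(\sum_Qa_Qf_Q\Big)^2\le\frac{C\log\omega}\beta,
\]
under the conditions in \eqref{e:V3} and \eqref{e:V4}. At the points $x$
involved, $F_x/\psi^Q_x=1+O(\tau)$ and $f(x)=f_Q+O(\beta^{-1/2})$. This proves
\eqref{e:V2}--\eqref{e:V4} and the first bound in \eqref{e:V1}.

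For the second bound in \eqref{e:V1} we construct a flow. We may assume
$f(x_Q)>0$. Let $m=\max(0,\min_{Q^{(2)}}f)$, so that
$f(x_Q)\le m+2\varepsilon_Q$. The function $\tilde f=\min(f_+,m)$ equals $m$ on
$Q^{(2)}$, vanishes off $P^+$, and has $\cD_F(\tilde f)\le1$. Let
$\theta(y)=\frac1{2\pi}\arg(\rho^{-1/2}(y-x_Q))$. For $e\notin Q^{(1)}$, define
$\sj_e(\theta\circ\Phi)$ using a branch of $\theta$ that is continuous on the
convex hull of $\Phi(Y_e)$. This flow is divergence free outside $Q^{(2)}$.

Its flux out of $Q^{(2)}$ is $\pm1$. Indeed, $\theta\circ\Phi-\theta$ is single
valued there, so it carries no flux. The flux of $\sj(\theta)$ does not depend on
the contour, and tends to $\pm1$ on large contours by the formula for the mean
current after \eqref{e:flow}. Hence
$m=|\sum_e\sj_e(\theta\circ\Phi)\nabla_e\tilde f|$. By the Cauchy--Schwarz
inequality and \eqref{e:chain}, on $\cA$,
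\[
 \beta m^2\le\sum_{e\in P^{(11)}\setminus Q^{(1)}}\frac{M_e(\theta\circ\Phi)}{F_e}
 \le\sum_{Q'\subset P^{(11)}\setminus Q^{(1)}}\ell^2\ip{\nabla\theta(x_{Q'}),\sr(Q')\nabla\theta(x_{Q'})}+C .
\]
The right-hand side does not depend on $f$. Since $\E[\sr(Q');\cA]\le\rho$, its
mean on $\cA$ is at most
\[
 \int_{\ell\le|y-x_Q|_\rho\le K\ell}\ip{\nabla\theta,\rho\nabla\theta}\,dy+C=\frac{\sqrt{\det\rho}\,\log K}{2\pi}+C .
\]
Thus $\E[T;\cA]\le(1+o(1))\nu$, and \eqref{e:V1} follows.

\medskip\noindent\emph{Step 5: expansion to second order.}
Put $\bar\delta=\frac12\Delta_\rho h$ and $N=\rho^{1/2}\nabla^2h\,\rho^{1/2}$. Let
$\ip{\cdot}$ denote the expectation on $\cA$ together with the average over
$y\in P$, and let $Q(y)$ be the cell containing $y$. On $\cA$,
\[
 \bar\delta(y)=(30\ell)^2\sum_{Q'\in\cS}\delta_{Q'}\,(g_{\omega\ell}-g_{K\ell/\omega})(y-x_{Q'}).
\]
Except for a fraction $O(1/\omega)$ of the points $y$, the weights
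$(30\ell)^2g_{\omega\ell}(y-x_{Q'})$ sum to $1+O(1/\omega)$. They are carried by
cells at distance of order $\omega$ from $Q(y)$. So \eqref{e:V1}, \eqref{e:V3}
and \eqref{e:V4} give
\begin{equation}\label{e:bar}
 \ip{(\bar\delta-\delta_{Q(y)})^2}=o(\nu),\qquad \ip{\bar\delta^2}\le(1+o(1))\nu .
\end{equation}
As $h$ has compact support in $P$, integration by parts gives
\begin{equation}\label{e:N}
 \tr N=2\bar\delta,\qquad \ip{\tr N^2}=4\ip{\bar\delta^2}.
\end{equation}
By \eqref{e:V1} and the bounds on $\sk$, the $L^4(\cA)$ norm of $N(y)$ is
$O(\sqrt\nu\log K)$. That of the oscillation of $N$ on any square of side
$\sqrt\omega\,\ell$ is $O(\sqrt{\nu/\omega})$.

On $\cA$ the map $\Theta$ is the identity near $P$, so
\begin{equation}\label{e:rP}
 \sr(P)=\frac1{K^2}\sum_{Q\subset P}\ \sum_{e=\{i,j\}\in Q}
 \frac{M_e(\Phi+\Xi\circ\Phi)}{\ell^2\psi^Q_e\,(1+\delta^Q_i)(1+\delta^Q_j)} .
\end{equation}
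In particular $\sr(P)$ is bounded on $\cA$. By Step~3 and \eqref{e:q},
$\rho_{n+1}=\E[\sr(P);\cA]+O(\beta^{-9})$. Restricting the term of $e$ to $\cA_e$
costs $O(\beta^{-3})$. We then expand it in the variables $\delta$, which are at
most $\tau$ in absolute value. The terms of order three and higher contribute
$O(K^C\tau^3)=o(\nu)$. The term of order zero contributes $\rho+O(\beta^{-3})$.

The first-order terms are multiples of $\delta^Q_i$, of $\delta^Q_j$, and of
$\delta_{Q'}$ for $Q'\in\cS$. The coefficients are $\cF_{Q^+}$-measurable and
$O(\mu_e)$. Since $\sk$ is constant near the origin, only cells $Q'$ at distance
more than $30$ from $Q$ occur. Apply the second bound of \eqref{e:mom} with
$\Lambda=Q^+$ or $\Lambda=Q^+\cup Q'^+$, and with $\cB=\cA_e$. By
\eqref{e:rough}, \eqref{e:q} and the Cauchy--Schwarz inequality, these terms
contribute $O(K^2\beta^{-0.45}\beta^{-1.5})=o(\nu)$.

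In the second-order terms, replace $\delta^Q_i$ and $\delta^Q_j$ by
$\bar\delta(y)$, replace $\Xi\circ\Phi$ by $\nabla\Xi(y)\Phi$, and average over
$y\in Q$. By \eqref{e:chain}, \eqref{e:V2}, \eqref{e:bar}, \eqref{e:N} and the
Cauchy--Schwarz inequality, the error is $o(\nu)$. Restoring the exceptional
edges costs $O(\beta^{-3})$. With
$\tilde\sr=\rho^{-1/2}\sr(Q(y))\rho^{-1/2}$, we obtain
\[
 \rho^{-1/2}\rho_{n+1}\rho^{-1/2}
 =I+\ip{3\bar\delta^2\tilde\sr-2\bar\delta(N\tilde\sr+\tilde\sr N)+N\tilde\sr N}+o(\nu).
\]
The matrices $\tilde\sr\,1_{\tr\sr\le C_1}$ are bounded, have mean $I$, and have
finite range of dependence. Their average over a square of side
$\sqrt\omega\,\ell$ is thus within $O(\omega^{-1/2})$ of $I$ in $L^2$. By the
$L^4$ bounds on $N$ and its oscillation, we may replace $\tilde\sr$ by $I$ at a
cost $O(\omega^{-1/2}\nu\log^2K)=o(\nu)$. Therefore
\[
 \nu B=\ip{3\bar\delta^2I-4\bar\delta N+N^2}+o(\nu).
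\]
By \eqref{e:N}, the first term on the right has trace
$(6-8+4)\ip{\bar\delta^2}$ and norm at most $(3+8+4)\ip{\bar\delta^2}$. Now
\eqref{e:bar} gives \eqref{e:rec}.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Choose $C_0$ with
$C_0^{-1}I\le e^{-20/\epsilon}\bar\rho\le e^{20/\epsilon}\bar\rho\le C_0I$, and
then $C_1$ as in Proposition~\ref{prop:ind}.

For a $0$-cell $Q$, eliminate the boundedly many vertices of $Q^+$ in
lexicographic order. At each step $w\ge c\beta$, since some neighbour has not
been eliminated. By \eqref{e:IG}, all the variables $A$ are $1+O(\beta^{-0.4})$
outside an event of probability $O(\beta^{-20})$. Each $\psi^Q_v$ is the
corresponding $A$ times a convex combination of values at vertices not yet
eliminated. So $\psi^Q=1+O(\beta^{-0.4})$ on the same event. Hence $0$-cells are
bad with probability at most $\beta^{-10}$, and $\rho_0=\bar\rho+o(1)$.

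Let $s_n=(\det\rho_n)^{-1/2}$, so that $s_0\ge(1-\epsilon)\sigma$. Since
$\sqrt{\det(I+\nu B)}\le1+\frac12\nu\tr B$, \eqref{e:rec} gives
\[
 s_{n+1}\ge s_n-(1+\epsilon)\frac{\log K}{2\pi\beta}.
\]
As long as $n\log K\le2\pi\sigma\beta(1-3\epsilon)$, it follows that
$s_n\ge\epsilon\sigma$ and $\sum_{m<n}\nu_m\le1/\epsilon$. With $\|B\|\le16$ this
keeps $\rho_n$ between $C_0^{-1}I$ and $C_0I$, so the induction continues. We
arrive at a scale $\ell\ge K^{-1}e^{2\pi\sigma\beta(1-3\epsilon)}$ at which cells
are bad with probability at most $\beta^{-10}$.

Let $x$ be large and let $Q$ be the cell of side $\ell$ containing it. Let $Q_0$
be a cell at distance $1000$ from the origin, in the direction of $x$. Goodness
has finite range of dependence, so the standard Peierls argument applies. With
probability at least $3/4$, it joins $Q_0$ to $Q$ by a path of at most
$C|x|/\ell$ adjacent good cells $Q'$ with $0\notin Q'^+$. On this event,
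Lemma~\ref{lem:harnack}(i) with $F=U$ gives
\[
 U_x\ge e^{-C|x|/\ell}\,\psi^Q_x\,\frac{U_{x_{Q_0}}}{\psi^{Q_0}_{x_{Q_0}}} .
\]
The last two factors are positive, and each has one of finitely many laws as $x$
varies. So their product exceeds some $c=c(\beta)>0$ with probability at least
$3/4$. Since $\epsilon$ was arbitrary, the theorem follows.
\end{proof}

\end{document}
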